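\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conv}[thm]{Convention}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\A{\mathbb{A}}
\def\E{\mathbb{E}}
\def\Zh{\widehat{\mathbb{Z}}}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}

\title[A local--global principle for linear patterns]{A local--global principle for linear patterns and applications to partition regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a structure theorem which describes a bounded function on $\Z^{D}$ along all nondegenerate linear systems of a given length simultaneously. We deduce that an arbitrary family of such systems is density regular if and only if it is density regular for measurable subsets of $\R^{D}\times\Zh^{D}$. We also show that the theorems of Szemer\'edi and Rado persist under perturbations of the system which are small at the real place and modulo every integer. This gives regularity results for nonlinear equations in few variables, with all variables of the same color. For example, every set of positive upper density contains six distinct integers with $x^{3}+y^{3}+z^{3}=u^{3}+v^{3}+w^{3}$, and every finite coloring of $\N$ has six distinct integers of one color with $x^{4}+y^{4}+z^{4}=u^{4}+v^{4}+w^{4}$.
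\end{abstract}

\maketitle

\section{Introduction}

\subsection{Structure theory for linear patterns}
The decomposition theorems of higher order Fourier analysis \cite{GTr,GTZ} reduce the count of a fixed linear pattern in a set of integers to an integral over a nilmanifold. The solutions of a nonlinear equation often contain infinitely many linear patterns, none of which is individually unavoidable. One is then led to ask when a whole family of patterns is unavoidable.

\begin{defn}[Linear system]
Let $D\geq1$ and $\ell\geq2$. A \emph{linear system} is a subspace $V$ of $(\Q^{D})^{\ell}$. It is \emph{nondegenerate} if $x\mapsto(x_{i},x_{j})$ maps $V$ onto $\Q^{D}\times\Q^{D}$ for all $i\neq j$. Put $B_{N}=[-N,N]^{D}\cap\Z^{D}$. A set $A\subset\Z^{D}$ is \emph{$V$-rich} if
$$\limsup_{N\to\infty}N^{-\dim V}\,\bigl|V\cap(A\cap B_{N})^{\ell}\bigr|>0.$$
A family $\mathcal F$ of systems is \emph{density regular} if every $A\subset\Z^{D}$ of positive upper density (along the boxes $B_N$) is $V$-rich for some $V\in\mathcal F$.
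\end{defn}

We allow $D>1$ in order to include $\Z[i]$ and other rings of integers. A system of nonzero linear forms over a number field is nondegenerate exactly when no two of the forms are proportional. If $V$ is nondegenerate, a $V$-rich set contains points of $V$ with distinct coordinates.

For $D=1$, a single system is density regular if and only if it contains $(1,\dots,1)$; this follows from Szemer\'edi's theorem \cite{Sz,FGR}. The systems which do not contain this vector are excluded by congruence conditions or by conditions on size. For an infinite family one might expect further obstructions, coming from Bohr sets or nilsequences. Our main result, Theorem \ref{LG}, says that there are none: a family of nondegenerate systems is density regular as soon as it is so for measurable subsets of $\R^{D}\times\Zh^{D}$. No algebraic structure is assumed on the family. A companion result, Theorem \ref{stab}, shows that the hypotheses in the theorems of Szemer\'edi and Rado \cite{R} need only hold approximately. Here is a special case.

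\begin{cor}\label{c1}
Let $A\subset\N$ have positive upper density and let $\ell\geq2$. There exists $Q\in\N$ with the following property. Let $(a_{j},b_{j})\in\N\times\Z$, $1\leq j\leq\ell$, be distinct pairs of coprime integers such that
$$a_{j}\equiv1\bmod Q\quad\text{and}\quad|a_{j}/a_{1}-1|\leq1/Q\quad\text{for all }j.$$
Then $A$ contains distinct elements $a_{1}x+b_{1}y,\dots,a_{\ell}x+b_{\ell}y$ for some $x,y\in\Q$.
\end{cor}

\subsection{Partition regularity results for nonlinear equations}
Frantzikinakis and Host \cite{FH} used a structure theorem for multiplicative functions to solve certain quadratic equations with two of the variables of the same color. Sun \cite{S1,S2} extended this approach to $\Z[i]$ and then to all number fields; see \cite{FKM,DFKS} for later work. These arguments pass through the spectral theorem, which handles two variables at a time. Results with all variables of the same color have mostly come from the circle method \cite{BP,C,CLP}. For instance, Chow, Lindqvist and Prendiville \cite{CLP} established Rado's criterion for all diagonal cubic equations in at least eight variables. Another method, due to Lefmann \cite{L}, finds one partition regular linear space inside the solution set. Our theorems allow that space to consist entirely of trivial solutions, provided that it is a limit of nontrivial ones.

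\begin{cor}\label{c2}
(i) Every subset of $\N$ of positive upper density contains six distinct elements with
$$x^{3}+y^{3}+z^{3}=u^{3}+v^{3}+w^{3},\qquad x+y+z=u+v+w.$$

(ii) Every finite coloring of $\N$ has six distinct elements of the same color with
$$x^{4}+y^{4}+z^{4}=u^{4}+v^{4}+w^{4},\qquad x^{2}+y^{2}+z^{2}=u^{2}+v^{2}+w^{2}.$$
\end{cor}

The general statement behind these examples is Proposition \ref{scroll}. The parameter of the family can also be given the same color as the other variables. The hypothesis on $J$ below is of the kind shown to be necessary in \cite{BLM}.

\begin{cor}\label{c3}
Let $\ell\geq3$, and let $a_{1},\dots,a_{\ell}\in\Z[t]$ have the same degree and nonzero constant terms, and be pairwise coprime in $\Q[t]$. Suppose that for some nonempty $J\subset\{1,\dots,\ell\}$ both the leading coefficients and the constant terms of the $a_{j}$, $j\in J$, sum to zero. Then every finite coloring of $\N$ has a solution of
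$$a_{1}(t)x_{1}+\dots+a_{\ell}(t)x_{\ell}=0$$
with $t,x_{1},\dots,x_{\ell}$ all of the same color.
\end{cor}

An example is $(t^{2}+t+1)x+(t^{2}+2)y=(t^{2}+1)z$. Working over $\Z[i]$, we also obtain patterns made of arbitrarily many quadratic forms.

\begin{cor}\label{c4}
Let $M_{1},\dots,M_{\ell}\colon\Q^{d}\to\Q(i)$ be $\Q$-linear maps such that $(M_{j},M_{j'})$ is onto $\Q(i)^{2}$ for $j\neq j'$, and such that $M_{1}(v_{0})=\dots=M_{\ell}(v_{0})=1$ for some $v_{0}$. Then every subset of $\Z[i]$ of positive upper density contains elements $\gamma M_{1}(v),\dots,\gamma M_{\ell}(v)$ of distinct nonzero norms, with $\gamma\in\Z[i]$ and $v\in\Q^{d}$. In particular, every finite coloring of $\N$ has distinct elements $k|M_{1}(v)|^{2},\dots,k|M_{\ell}(v)|^{2}$ of the same color.
\end{cor}

The central problem behind \cite{FH,S1} is to give all three variables of an equation such as $x^{2}+y^{2}=z^{2}$ or $x^{2}+y^{2}=2z^{2}$ the same color. We do not solve it. The linear spaces on these cones have proportional coordinates, so they are degenerate, and Gowers norms do not control them.

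\subsection{Outline and method of the paper}
Section 2 contains the statements. In Section 3 we derive the regularity theorems from the structure theorem, and in Section 4 we prove the corollaries. The structure theorem itself is proved in Sections 5--7.

The analytic inputs are the inverse theorem of Green, Tao and Ziegler \cite{GTZ} and the equidistribution theorem of Green and Tao \cite{GT}. Our systems are not translation invariant, so we use Altman's idea \cite{A} of making each homogeneous part of a polynomial sequence irrational in the Lie algebra. Lemma \ref{fact} and Proposition \ref{equi} are qualitative multidimensional forms of his factorization and counting lemmas. Continuous models for linear patterns were studied earlier in \cite{CS,CSz}.

The new step is to let the system vary inside one model. Each system defines a homogeneous measure on a power of an infinite dimensional nilmanifold. Limits of these measures are again homogeneous, as in the theorem of Mozes and Shah \cite{MS}, and the limiting group is governed by polynomial conditions on the systems. Polynomial conditions pass to real limit points. Hence systems which approach the diagonal at the real place produce a limit measure which is \emph{exactly} invariant under the diagonal nilpotent group, and this invariance forces recurrence.

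\section{Precise statement of the main theorems}

\begin{conv}
The integers $D\geq1$ and $\ell\geq2$ are fixed, and $s=\ell-1$. The \emph{local space} is $L=\R^{D}\times\Zh^{D}$, with the product of Lebesgue measure and Haar probability measure, and $L_{1}=[-1,1]^{D}\times\Zh^{D}$. For a system $V$ we write $V_{\Z}=V\cap(\Z^{D})^{\ell}$. We let $\lambda_{V}$ be the Haar measure on $(V_{\Z}\otimes\R)\times(V_{\Z}\otimes\Zh)\subset L^{\ell}$ for which $V_{\Z}$ has covolume $1$ in the first factor and the second factor has mass $1$. The \emph{index} of a nondegenerate system is the largest index in $\Z^{D}$ of a coordinate projection of $V_{\Z}$.
\end{conv}

\begin{thm}[Local--global principle]\label{LG}
Let $\mathcal F$ be any family of nondegenerate systems in $(\Q^{D})^{\ell}$. The following are equivalent:

(i) $\mathcal F$ is density regular;

(ii) for every Borel set $S\subset L$ of positive measure there exists $V\in\mathcal F$ with $\lambda_{V}(S^{\ell})>0$.
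\end{thm}

\begin{defn}[Scheme]
Let $J_{1},\dots,J_{m}$ be an ordered partition of $\{1,\dots,\ell\}$. A \emph{scheme} for it is a collection $c$ of linear maps $c_{a,j}\colon\Q^{D}\to\Q^{D}$, $1\leq a\leq m$, $1\leq j\leq\ell$, such that $c_{a,j}$ is the identity for $j\in J_{a}$ and is zero for $j\in J_{a+1}\cup\dots\cup J_{m}$. We write $c_{a}(x)=(c_{a,1}x,\dots,c_{a,\ell}x)$.
\end{defn}

For $D=1$, Rado's columns condition says precisely that $V$ contains the images of $c_{1},\dots,c_{m}$ for some scheme $c$.

\begin{defn}[Asymptotic regularity]\label{asy}
A sequence $(V_{n})$ of nondegenerate systems of bounded index is \emph{asymptotically regular} if there are $q_{0}\in\N$ and two schemes $c,c'$ for the same ordered partition such that, for every $a$,

(a) the distance from $c_{a}(x)$ to $V_{n}\otimes\R$ tends to $0$ for every $x\in\Q^{D}$;

(b) for every $x\in q_{0}\Z^{D}$ and $q\in\N$ we have $c'_{a}(x)\in(V_{n})_{\Z}+q(\Z^{D})^{\ell}$ for all large $n$.

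\noindent It is \emph{asymptotically invariant} if this holds with $m=1$ and $q_{0}=1$.
\end{defn}

\begin{thm}[Stability of the theorems of Szemer\'edi and Rado]\label{stab}
\

(i) Let $A\subset\Z^{D}$ have positive upper density. For every asymptotically invariant sequence $(V_{n})$, the set $A$ is $V_{n}$-rich for all large $n$.

(ii) Every finite coloring of $\N^{D}$ has a color class $A$ with the following properties. The set $A\cap q\Z^{D}$ is infinite for every $q\in\N$, and for every asymptotically regular sequence $(V_{n})$, the set $A$ is $V_{n}$-rich for all large $n$.
\end{thm}

\begin{rem}
For $D=1$, a family of nondegenerate systems of bounded index is therefore density regular if and only if it contains an asymptotically invariant sequence, repetitions being allowed. For necessity, apply Theorem \ref{LG} to the sets $S=[1,1+1/n]\times(1+n!\,\Zh)$.
\end{rem}

We now describe the space on which the structure theorem takes place. Let $\A$ be the ring of adeles of $\Q$. If $\h$ is a nilpotent Lie algebra over $\Q$ and $H$ is the associated unipotent group, then $H(\A)/H(\Q)$ is compact and has a unique invariant probability measure. By strong approximation, it is the inverse limit of the nilmanifolds $H(\R)/\Gamma$, where $\Gamma$ runs over the lattices of $H(\R)$ contained in $H(\Q)$.

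\begin{defn}[Model space]
A \emph{label set} is a set $\Theta$ with a map $\deg\colon\Theta\to\{1,\dots,s\}$. For finite $\Theta$, let $\g_{\Theta}$ be the free $s$-step nilpotent Lie algebra over $\Q$ on the vector space $\bigoplus_{\theta\in\Theta}\mathrm{Sym}^{\deg\theta}(\Q^{D})$. For $x\in\Q^{D}$, let $x^{\theta}\in\g_{\Theta}$ be the symmetric power of $x$ in the summand indexed by $\theta$; we use the same notation for real $x$. These elements generate $\g_{\Theta}$. Every linear map $c$ of $\Q^{D}$ induces an endomorphism $c_{*}$ with $c_{*}(x^{\theta})=(cx)^{\theta}$. Let $G_{\Theta}$ be the associated group and $Y_{\Theta}=G_{\Theta}(\A)/G_{\Theta}(\Q)$.

Given finite label sets $\Theta_{1}\subset\Theta_{2}\subset\cdots$, we write $\g_{k},G_{k},Y_{k}$ for the objects attached to $\Theta_{k}$. The inclusion $\g_{k}\subset\g_{k+1}$ has a retraction which kills the new generators, and both maps commute with every $c_{*}$. Through the retractions, the group $G=\bigcup_{k}G_{k}(\A)$ acts on $Y=\varprojlim Y_{k}$, preserving its natural probability measure. The \emph{model space} is $\Omega=L\times Y$, with the product measure. The base points of all these spaces are denoted by $o$.
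\end{defn}

For a subalgebra $\h\subset\g_{k}^{\ell}$, always taken over $\Q$, let $\mu_{\h}$ be the invariant probability measure on $H(\A)/H(\Q)\subset Y_{k}^{\ell}$. For a system $V$, let $\h_{k}(V)$ be the subalgebra generated by
$$x^{\theta}:=(x_{1}^{\theta},\dots,x_{\ell}^{\theta}),\qquad x\in V,\ \theta\in\Theta_{k}.$$
The retraction maps $\h_{k+1}(V)$ onto $\h_{k}(V)$, so the measures $\mu_{\h_{k}(V)}$ define a measure $\mu_{V}$ on $Y^{\ell}$. If $V$ is nondegenerate, then $\h_{k}(V)$ projects onto each factor, and every marginal of $\mu_{V}$ is the natural measure of $Y$. We put $\nu_{V}=\lambda_{V}\times\mu_{V}$, a measure on $\Omega^{\ell}$.

\begin{thm}[Structure theorem]\label{str}
Let $f_{1},\dots,f_{r}\colon\Z^{D}\to[0,1]$, and let $\mathcal N\subset\N$ be infinite. There exist a model space $\Omega$, Borel functions $F_{1},\dots,F_{r}\colon\Omega\to[0,1]$ vanishing outside $L_{1}\times Y$, and maps $z_{N}(n)=(n/N,n,y_{N}(n))$ from $\Z^{D}$ to $\Omega$, such that the following hold for every $i$ as $N\to\infty$ along a subsequence of $\mathcal N$.

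(i) For every continuous $\Psi$ on $\Omega$,
$$N^{-D}\sum_{n\in B_{N}}\Psi(z_{N}(n))\to\int_{L_{1}\times Y}\Psi,\qquad N^{-D}\sum_{n\in B_{N}}f_{i}(n)\Psi(z_{N}(n))\to\int_{\Omega}F_{i}\Psi.$$

(ii) For every nondegenerate system $V\subset(\Q^{D})^{\ell}$,
$$N^{-\dim V}\sum_{x\in V\cap B_{N}^{\ell}}f_{i}(x_{1})\cdots f_{i}(x_{\ell})\to\int F_{i}^{\otimes\ell}\,d\nu_{V}.$$
\end{thm}

\begin{prop}[Limits of systems]\label{lim}
Fix a model space. Every sequence of systems $(V_{n})$ has a subsequence along which $\mu_{V_{n}}$ converges weakly to a measure $\mu$ with the following property. For every $k$, the image of $\mu$ in $Y_{k}^{\ell}$ is $\mu_{\h_{k}}$, where $\h_{k}$ is a subalgebra containing $\h_{k}(V_{n})$ for all large $n$ in the subsequence.
\end{prop}

\section{Density and partition regularity}

In this section we assume Theorem \ref{str} and Proposition \ref{lim}, and prove Theorems \ref{LG} and \ref{stab}. We begin with the link between the real place and the nilpotent part.

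\begin{lem}\label{link}
In Proposition \ref{lim}, let $x\in(\R^{D})^{\ell}$ be a limit of points of $V_{n}\otimes\R$ along the subsequence. Then $x^{\theta}\in\h_{k}\otimes\R$ for all $k$ and $\theta\in\Theta_{k}$.
\end{lem}

\begin{proof}
The condition $x^{\theta}\in\h_{k}\otimes\R$ is a system of polynomial equations in $x$. For large $n$ it holds on $V_{n}$, hence on $V_{n}\otimes\R$, and it passes to the limit.
\end{proof}

Let $c,c'$ be schemes for the same ordered partition, and suppose that every $c'_{a,j}$ maps $q_{0}\Z^{D}$ into $\Z^{D}$. The group $\mathcal H=\R^{D}\times q_{0}\Zh^{D}\times G$ acts on $\Omega$. For $1\leq a\leq m$, define an action $\tau_{a}$ of $\mathcal H$ on $\Omega^{\ell}$ by letting $(u,\zeta,g)$ act on the $j$-th coordinate as
$$(c_{a,j}u,\ c'_{a,j}\zeta,\ (c_{a,j})_{*}g)\in L\times G.$$
Thus $\tau_{a}$ is the given action on the coordinates in $J_{a}$, and it is trivial on the coordinates in later blocks.

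\begin{prop}[Recurrence in the model]\label{rec}
Let $\nu$ be a Radon measure on $\Omega^{\ell}$ which is invariant under $\tau_{1},\dots,\tau_{m}$, has $o$ in its support, and has absolutely continuous marginals. If a Borel set $B\subset\Omega$ meets every neighborhood of $o$ in positive measure, then $\nu(B^{\ell})>0$. If $m=q_{0}=1$, the same holds for every $B$ of positive measure.
\end{prop}

\begin{proof}
We pass to a finite level as in the proof that multiple recurrence survives inverse limits \cite{FKO}. Write $\Omega_{k}=L\times Y_{k}$ and $\mathcal H_{k}=\R^{D}\times q_{0}\Zh^{D}\times G_{k}(\A)$. A set or function has \emph{level $k$} if it is pulled back from $\Omega_{k}$ or $\Omega_{k}^{\ell}$. Let $E_{a}$ be the set of $\omega\in\Omega^{\ell}$ with $\omega_{j}\in B$ for all $j\in J_{a}\cup\dots\cup J_{m}$, and let $E_{m+1}=\Omega^{\ell}$. We show by downward induction on $a$ that
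\begin{equation}\label{ind}
\nu(E_{a}\cap W)>0\quad\text{for every neighborhood $W$ of $o$.}
\end{equation}
This holds for $a=m+1$ by hypothesis. Assume it for $a+1$.

\textbf{Step 1: A set of translations.} We may assume that $W$ has some level $k_{0}$. Choose an open neighborhood $O$ of the identity in $\mathcal H_{k_{0}}$ and a neighborhood $W_{0}$ of $o$ of level $k_{0}$ with $\tau_{a}(O)W_{0}\subset W$. For $k\geq k_{0}$, let $O_{k}$ be the preimage of $O$ in $\mathcal H_{k}$. Then $\tau_{a}(O_{k})W_{0}\subset W$, and $O_{k}\cdot o$ is the full preimage in $\Omega_{k}$ of the open set $O\cdot o\subset\Omega_{k_{0}}$.

Let $\beta_{k}$ be the conditional expectation of $\mathbf 1_{B}$ on $\Omega_{k}$. The set $B$ meets the preimage of $O\cdot o$ in positive measure, and $\beta_{k}\to\mathbf 1_{B}$ almost everywhere. Hence there are $k$ and a compact set $C\subset O_{k}$ of positive Haar measure with $\beta_{k}(h\cdot o)>1-1/\ell$ for $h\in C$. The function $\omega\mapsto\E_{h\in C}\beta_{k}(h\cdot\omega)$ is continuous on $\Omega_{k}$, since translation is continuous on $L^{1}(\mathcal H_{k})$. So there is a relatively compact open neighborhood $W_{1}\subset W_{0}$ of $o$, of level $k$, such that
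\begin{equation}\label{avg}
\E_{h\in C}\,\beta_{k}(h\cdot\omega_{j})>1-1/\ell\qquad\text{for all }\omega\in W_{1}\text{ and all }j.
\end{equation}

\textbf{Step 2: Averaging.} Let $\sigma$ be the restriction of $\nu$ to $E_{a+1}\cap W_{1}$. It is finite, and it is nonzero by the induction hypothesis. Put $\sigma'=\E_{h\in C}\,\tau_{a}(h)_{*}\sigma$. As $\tau_{a}$ preserves $\nu$ and $E_{a+1}$, we have $\sigma'\leq\nu$, and $\sigma'$ is carried by $E_{a+1}\cap W$.

Let $K$ be the kernel of the retraction $G\to G_{k}(\A)$. The group $\tau_{a}(K)$ preserves every set of level $k$, so it preserves $\sigma$. Since $K$ is normal in $\mathcal H$, it also preserves $\sigma'$. Therefore, for $j\in J_{a}$, the $j$-th marginal of $\sigma'$ has a $K$-invariant density. This density has level $k$, because $K$ acts transitively on the fibers of $Y_{k'}\to Y_{k}$ for every $k'\geq k$. By (\ref{avg}),
$$\sigma'\{\omega\colon\omega_{j}\in B\}=\int\beta_{k}(\omega_{j})\,d\sigma'=\int\E_{h\in C}\,\beta_{k}(h\cdot\omega_{j})\,d\sigma>(1-1/\ell)\,\sigma'(\Omega^{\ell}).$$
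As $|J_{a}|\leq\ell$, we get $\sigma'(E_{a})>0$, which proves (\ref{ind}). The first assertion is the case $a=1$.

If $m=q_{0}=1$, run the same argument with $W=W_{0}=\Omega^{\ell}$ and $O=\mathcal H_{k_{0}}$. Then $O\cdot o=\Omega_{k_{0}}$, so we only need $B$ to have positive measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
For (i), apply Theorem \ref{str} to $\mathbf 1_{A}$, along a sequence realizing the upper density of $A$. The resulting function $F$ has positive integral.

For (ii), apply it to the indicator functions of the color classes. By Theorem \ref{str}(i), $\sum_{i}F_{i}=1$ almost everywhere on $(0,1)^{D}\times\Zh^{D}\times Y$. So there is a color class $A$ whose function $F$ is positive on a subset of positive measure of every neighborhood of $o$. Testing against the indicator function of $\R^{D}\times q\Zh^{D}\times Y$ shows that $A\cap q\Z^{D}$ is infinite.

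In either case, suppose that the conclusion fails for a sequence $(V_{n})$. After passing to a subsequence, Theorem \ref{str}(ii) gives $\int F^{\otimes\ell}\,d\nu_{V_{n}}=0$ for all $n$. Let $\rho_{n}$ be the Haar probability measure on $(V_{n})_{\Z}\otimes\Zh$. Let $\nu_{n}$ be the product of the Euclidean volume on $V_{n}\otimes\R$ with $\rho_{n}\times\mu_{V_{n}}$; it is a multiple of $\nu_{V_{n}}$. We may assume that $V_{n}\otimes\R\to U$ in a Grassmannian, that $\rho_{n}\to\rho$ weakly, and that $\mu_{V_{n}}\to\mu$ as in Proposition \ref{lim}. Then $\nu_{n}$ converges vaguely to $\nu=\mathrm{vol}_{U}\times\rho\times\mu$.

By Definition \ref{asy}(a), $U$ contains $c_{a}(\R^{D})$ for every $a$, so it projects onto every coordinate. Also, the indices of the $V_{n}$ are bounded. Hence, for every compact subset of $\Omega^{\ell}$, the restrictions of $\nu_{n}$ to it have marginals with uniformly bounded densities for large $n$, and the same holds for $\nu$. Approximating $F$ in $L^{1}$ by continuous $[0,1]$-valued functions supported in a fixed compact set, we obtain
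\begin{equation}\label{zero}
\int F^{\otimes\ell}\,d\nu=\lim_{n\to\infty}\int F^{\otimes\ell}\,d\nu_{n}=0.
\end{equation}

By Definition \ref{asy}(b), the image of $\rho$ modulo any $q$ is the uniform measure on a subgroup which contains the reduction of $c'_{a}(q_{0}\Z^{D})$. By Lemma \ref{link}, $\h_{k}$ contains $c_{a}(x)^{\theta}=((c_{a,j})_{*}x^{\theta})_{j}$ for all $x\in\Q^{D}$ and $\theta\in\Theta_{k}$. Since the $x^{\theta}$ generate $\g_{k}$, it contains $((c_{a,j})_{*}X)_{j}$ for every $X\in\g_{k}$. Thus $\nu$ is invariant under every $\tau_{a}$, and $o$ lies in its support. Proposition \ref{rec}, applied to $B=\{F>0\}$, contradicts (\ref{zero}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{LG}]
(ii)$\Rightarrow$(i). Suppose that $A$ has positive upper density and is not $V$-rich for any $V\in\mathcal F$. Let $F$ be the function given by Theorem \ref{str} along a sequence realizing the upper density, and write $F_{\xi}=F(\xi,\cdot)$ for $\xi\in L$. For every $V\in\mathcal F$ we have
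\begin{equation}\label{fib}
\int F_{\xi_{1}}\otimes\dots\otimes F_{\xi_{\ell}}\,d\mu_{V}=0
\end{equation}
for $\lambda_{V}$-almost every $(\xi_{1},\dots,\xi_{\ell})$.

By Lusin's theorem there is a compact set $S\subset L$ of positive measure on which $\xi\mapsto F_{\xi}\in L^{1}(Y)$ is continuous and nonzero. Choose $\xi=(u,\zeta)\in S$ such that every neighborhood of $\xi$ meets $S$ in positive measure, and such that the coordinates of $u\in\R^{D}$ are algebraically independent over $\Q$. Almost every point of $S$ has these properties.

Apply (ii) to the intersections of $S$ with a sequence of neighborhoods shrinking to $\xi$. We obtain systems $V_{n}\in\mathcal F$ and points of $S^{\ell}$ which tend to $(\xi,\dots,\xi)$ and satisfy (\ref{fib}) for $V_{n}$. Since the marginals of $\mu_{V_{n}}$ do not depend on $n$, it follows that $\int F_{\xi}^{\otimes\ell}\,d\mu_{V_{n}}\to0$. For the same reason, a limit $\mu$ given by Proposition \ref{lim} satisfies
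\begin{equation}\label{zero2}
\int F_{\xi}^{\otimes\ell}\,d\mu=0.
\end{equation}

The point $(u,\dots,u)$ is a limit of points of $V_{n}\otimes\R$. By Lemma \ref{link}, $(u^{\theta},\dots,u^{\theta})\in\h_{k}\otimes\R$ for $\theta\in\Theta_{k}$. These are polynomial equations in $u$ with rational coefficients, so by the choice of $u$ they hold identically. Hence $\h_{k}$ contains the diagonal copy of $\g_{k}$. Now apply Proposition \ref{rec} with $m=q_{0}=1$, with $\nu$ the product of $\mu$ and the Haar measure on the diagonal of $L^{\ell}$, and with $B=L\times\{F_{\xi}>0\}$. This contradicts (\ref{zero2}).

(i)$\Rightarrow$(ii). Suppose that $S$ has measure $\delta>0$ and that $\lambda_{V}(S^{\ell})=0$ for all $V\in\mathcal F$. We may assume that $S$ is compact and avoids $\{0\}\times\Zh^{D}$. Choose continuous functions $\phi_{k}\colon L\to[0,1]$ decreasing to $\mathbf 1_{S}$, all supported where $1/T\leq\|u\|_{\infty}\leq T$ for some $T$. Put
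$$A_{k}=\{n\in\Z^{D}\colon\phi_{k}(n/N_{k},n)>1/2\},\qquad A=\bigcup_{k}A_{k}.$$
Enumerate the countable family $\mathcal F$. We choose $N_{k}>kN_{k-1}$ so large that $|A_{k}|\geq\delta N_{k}^{D}/2$ and
$$N_{k}^{-\dim V}|V\cap A_{k}^{\ell}|\leq2^{\ell}\int\phi_{k}^{\otimes\ell}\,d\lambda_{V}+\frac1k$$
for the first $k$ members $V$ of $\mathcal F$. For fixed $V$ the right side tends to $0$. If $N_{k}/T\leq N<N_{k+1}/T$, then $A\cap B_{N}\subset A_{k}\cup B_{TN_{k-1}}$. Only $o(N^{\dim V})$ points of $V\cap B_{N}^{\ell}$ have a coordinate in $B_{TN_{k-1}}$. So $A$ has positive upper density and is not $V$-rich for any $V\in\mathcal F$.
\end{proof}

\section{Applications}

\begin{proof}[Proof of Corollary \ref{c1}]
The hypotheses imply that the span of $(a_{j})_{j}$ and $(b_{j})_{j}$ is nondegenerate of index $1$. If there were a counterexample for each $Q=n!$, the corresponding spans would form an asymptotically invariant sequence, contrary to Theorem \ref{stab}(i).
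\end{proof}

\begin{prop}[Rational scrolls]\label{scroll}
For $1\leq j\leq\ell$ let $\psi_{j}(a,b;X)=\sum_{i=1}^{d}p_{j,i}(a,b)X_{i}$, where $p_{j,i}\in\Z[a,b]$ is a form of degree $e_{i}$. Suppose that no two of the $\psi_{j}$ are proportional over $\Q(a,b)$, and that for each $j$ the forms $p_{j,1},\dots,p_{j,d}$ have no common zero in $\mathbb P^{1}(\mathbb C)$. Let $V(a,b)\subset\Q^{\ell}$ be the image of $X\mapsto\psi(a,b;X)=(\psi_{j}(a,b;X))_{j}$, and let $V_{n}=V(1+n\cdot n!,\,n!)$.

(i) If $(1,\dots,1)\in V(1,0)$, then every set of positive upper density is $V_{n}$-rich for all large $n$.

(ii) If $V(1,0)$ satisfies the columns condition, then every finite coloring of $\N$ has a class which is $V_{n}$-rich for all large $n$.
\end{prop}

\begin{proof}
Let $(a,b)=(1+n\cdot n!,n!)$. Two of the $\psi_{j}$ become proportional at only finitely many points of $\mathbb P^{1}$, so $V_{n}$ is nondegenerate for large $n$. By the Nullstellensatz there are $R,e\in\N$ such that, for each $j$, the $p_{j,i}$ generate an ideal of the integer polynomial ring containing $R$ times the $e$-th power of each variable. As $a$ and $b$ are coprime, $V_{n}$ has index at most $R$.

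Fix $X\in\Q^{d}$. Replacing $X_{i}$ by $a^{-e_{i}}X_{i}$ gives points of $V_{n}$ tending to $\psi(1,0;X)$. Also, for each $q$ we have $\psi(a,b;X)-\psi(1,0;X)\in q\Z^{\ell}$ for large $n$. So, apart from finitely many terms, $(V_{n})$ is asymptotically invariant in case (i) and asymptotically regular in case (ii). Theorem \ref{stab} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
(i) We use a family of lines on the Segre cubic. Put $(p,q,r)=(a-b,a,a+b)$ and $h=p^{2}+q^{2}+r^{2}+pq+qr+rp=6a^{2}+b^{2}$. Let
\begin{align*}
x&=pX+(h-2q^{2})Y,& y&=qX+(h-2r^{2})Y,& z&=rX+(h-2p^{2})Y,\\
u&=pX+(h-2r^{2})Y,& v&=qX+(h-2p^{2})Y,& w&=rX+(h-2q^{2})Y.
\end{align*}
The linear equation is clear. In the cubic equation the coefficients of $X^{3}$ and $Y^{3}$ agree. Those of $X^{2}Y$ and $XY^{2}$ agree because of the cyclic identities
$$\sum p^{2}(q^{2}-r^{2})=0,\qquad\sum p(q^{4}-r^{4})=h\sum p(q^{2}-r^{2}).$$
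The forms $h-2p^{2}$, $h-2q^{2}$, $h-2r^{2}$ equal $4a^{2}+4ab-b^{2}$, $4a^{2}+b^{2}$, $4a^{2}-4ab-b^{2}$. They are irreducible over $\Q$, so they share no zero with $p$, $q$ or $r$. At $(a,b)=(2,1)$ the six coefficient vectors are
$$(1,17),\ (2,7),\ (3,23),\ (1,7),\ (2,23),\ (3,17),$$
and no two are proportional. At $(a,b)=(1,0)$ all six forms equal $X+4Y$. Now apply Proposition \ref{scroll}(i).

(ii) Let
\begin{align*}
x&=(a-b)X-bY,& y&=bX+aY,& z&=aX+(a-b)Y,\\
u&=aX+bY,& v&=-bX+(a-b)Y,& w&=(a-b)X+aY.
\end{align*}
Then $z=x+y$, $w=u+v$, and
$$x^{2}+xy+y^{2}=u^{2}+uv+v^{2}=(a^{2}-ab+b^{2})(X^{2}+XY+Y^{2}).$$
Both equations follow from the classical identities $x^{2k}+y^{2k}+(x+y)^{2k}=2(x^{2}+xy+y^{2})^{k}$ for $k=1,2$. The two coefficients of each form have no common zero. At $(a,b)=(3,1)$ the coefficient vectors are
$$(2,-1),\ (1,3),\ (3,2),\ (3,1),\ (-1,2),\ (2,3),$$
and no two are proportional. Finally, $V(1,0)$ is spanned by $(1,0,1,1,0,1)$ and $(0,1,1,0,1,1)$, which form a scheme for $J_{1}=\{1,3,4,6\}$, $J_{2}=\{2,5\}$. Now apply Proposition \ref{scroll}(ii).
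\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
Let $A$ be the class given by Theorem \ref{stab}(ii). Choose $t_{n}\in A$ divisible by $n!$, and let $V_{n}$ be the hyperplane $\sum_{j}a_{j}(t_{n})x_{j}=0$. It is nondegenerate for large $n$. There is $R\in\N$ divisible by $\gcd(a_{i}(t),a_{j}(t))$ for all $t\in\Z$ and $i\neq j$, so the indices are bounded.

The hyperplanes defined by the leading coefficients and by the constant terms contain the images of schemes $c$ and $c'$, respectively, for the partition consisting of $J$ followed by its complement (omitted if empty). Condition (a) of Definition \ref{asy} holds because $V_{n}\otimes\R$ tends to the first hyperplane. If $x$ is an integer point of the second, then $t_{n}$ divides $\sum_{j}a_{j}(t_{n})x_{j}$. Once $qR$ divides $t_{n}$, this sum equals $q\sum_{j}a_{j}(t_{n})x'_{j}$ for some $x'\in\Z^{\ell}$, so that $x-qx'\in V_{n}$. This gives (b). Hence $A$ is $V_{n}$-rich for large $n$.
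\end{proof}

In the last application the indices are unbounded, and we use Theorem \ref{LG}. The local condition is checked with a Tur\'an--Kubilius second moment.

\begin{proof}[Proof of Corollary \ref{c4}]
Identify $L$ with $\mathbb C\times\widehat O$, where $\widehat O=\Z[i]\otimes\Zh=\prod_{\mathfrak p}O_{\mathfrak p}$. Let $V$ be the image of $(M_{1},\dots,M_{\ell})$. It suffices to check condition (ii) of Theorem \ref{LG} for the systems $\gamma V$, $0\neq\gamma\in\Z[i]$. Indeed, the points of $\gamma V$ with a zero coordinate or with two equal norms have density zero, and the last assertion follows by pulling the coloring back under the norm.

Let $S\subset L$ have positive measure, and let $\epsilon>0$. Consider the cells
$$\mathcal C=\{\zeta\in\widehat O\colon\zeta_{\mathfrak p}\in\alpha\beta(1+qO_{\mathfrak p})\text{ for all }\mathfrak p\mid q\},$$
where $\alpha\in\Z[i]$ is a product of primes dividing $q$ and $\beta\in\Z[i]$ is coprime to $q$. For $q=n!$ these cells form increasing countable partitions of a conull set, which generate its Borel sets. So there are a cell $\mathcal C$ and a disc $\Delta=\{u\colon|u-u_{0}|<3\eta|u_{0}|\}$, with $\eta<1$, such that $S$ has relative measure at least $1-\epsilon$ in $\Delta\times\mathcal C$.

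By Hecke's theorem \cite{He} on Gaussian primes in sectors and residue classes, there is a finite set $\mathcal P$ of pairwise nonassociate primes $\pi\equiv\beta\bmod q$ with $|\arg(\alpha\pi/u_{0})|<\eta$ and $\Sigma:=\sum_{\pi\in\mathcal P}|\pi|^{-2}\geq1$. Choose independently
\begin{itemize}
\item $\pi\in\mathcal P$ with probability $|\pi|^{-2}/\Sigma$;
\item $u$ uniformly in the ball of radius $\eta$ about $(1,\dots,1)$ in $V\otimes\R$;
\item $\zeta$ uniformly in $(1,\dots,1)+q(V_{\Z}\otimes\Zh)$.
\end{itemize}
Put $\gamma=\alpha\pi$ and $\xi=(|u_{0}/\gamma|\,\gamma u,\ \gamma\zeta)\in L^{\ell}$. Given $\pi$, the law of $\xi$ is absolutely continuous with respect to $\lambda_{\gamma V}$.

We have $\gamma(1+q\widehat O)=\mathcal C\cap\pi\widehat O$. Hence each $\xi_{j}$ lies in $\Delta\times\mathcal C$, and its density relative to the uniform probability measure there is at most $C\Sigma^{-1}\sum_{\pi\in\mathcal P}\mathbf 1_{\pi\widehat O}$, where $C$ depends only on $V$. The events $\pi\widehat O$ are independent on $\mathcal C$ and have probability $|\pi|^{-2}$, so this function has second moment at most $2C^{2}$. By the Cauchy--Schwarz inequality, the probability that $\xi\notin S^{\ell}$ is at most $\ell C\sqrt{2\epsilon}$. For small $\epsilon$ this is less than $1$, and then $\lambda_{\gamma V}(S^{\ell})>0$ for some $\gamma$.
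\end{proof}

\section{Inverse and factorization theorems}

It remains to prove Theorem \ref{str} and Proposition \ref{lim}.

\begin{conv}
Fix a nonprincipal ultrafilter on $\mathcal N$, and let $\lim_{N}$ denote the limit along it. Let ${}^{*}\R$ be the field of real sequences $(\theta_{N})$ modulo the ultrafilter. Let $\mathcal R\subset{}^{*}\R$ be the subring represented by rational sequences with bounded denominators, and let $\mathcal E_{i}$ be the $\Q$-subspace represented by sequences which are $O(N^{-i})$. For $1\leq i\leq s$ we have $\mathcal E_{i}\cap\mathcal R=0$, so we may fix a decomposition of $\Q$-vector spaces
\begin{equation}\label{split}
{}^{*}\R=\mathcal E_{i}\oplus\mathcal I_{i}\oplus\mathcal R.
\end{equation}
Choose a basis of each $\mathcal I_{i}$, give its elements degree $i$, and fix a representing sequence for each. From now on, label sets are subsets of the disjoint union of these bases, except in the proof of Proposition \ref{lim}, where they are arbitrary.

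For a finite label set $\Theta$ and $n\in\Z^{D}$, put
$$P_{\Theta}(n)=\sum_{\theta\in\Theta}\theta_{N}\,n^{\theta}\in\g_{\Theta}\otimes\R,\qquad z_{N}(n)=\bigl(n/N,\ n,\ \exp(P_{\Theta}(n))\cdot o\bigr)\in L\times Y_{\Theta}.$$
These maps are compatible with the retractions. A \emph{model function} is a continuous function $\Psi$ on some $L\times Y_{\Theta}$, and we write $\Psi^{\flat}=\mathbf 1_{B_{N}}\cdot(\Psi\circ z_{N})$.
\end{conv}

\begin{defn}[Gowers uniformity norm]
For a real function $f$ supported in $B_{N}$, let
$$\|f\|_{U}^{2^{\ell}}=N^{-D(\ell+1)}\sum_{n,h_{1},\dots,h_{\ell}\in\Z^{D}}\ \prod_{\epsilon\in\{0,1\}^{\ell}}f(n+\epsilon_{1}h_{1}+\dots+\epsilon_{\ell}h_{\ell}).$$
\end{defn}

The following estimate is standard.

\begin{lem}[Generalized von Neumann inequality]\label{vN}
Let $V$ be nondegenerate and let $N$ be large. If $f_{1},\dots,f_{\ell}\colon\Z^{D}\to[-1,1]$ are supported in $B_{N}$, then
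$$N^{-\dim V}\Bigl|\sum_{x\in V_{\Z}}f_{1}(x_{1})\cdots f_{\ell}(x_{\ell})\Bigr|\leq C_{V}\min_{j}\|f_{j}\|_{U}.$$
\end{lem}

\begin{proof}
Take a prime $\tilde N\in[CN,2CN]$, with $C$ large in terms of $V$, and let $\bar V$ be the reduction of $V_{\Z}$ modulo $\tilde N$. A point of $B_{N}^{\ell}$ lies in $V$ if and only if its reduction lies in $\bar V$. So it suffices to bound the average of the product over $\bar V$. Fix $j$. For $i\neq j$, nondegeneracy gives a linear map $\sigma_{i}\colon(\Z/\tilde N\Z)^{D}\to\bar V$ whose $i$-th coordinate is zero and whose $j$-th coordinate is the identity. Replace $x$ by $x+\sum_{i\neq j}\sigma_{i}(h_{i})$ and average over the $h_{i}$. The $i$-th factor is then independent of $h_{i}$. After $\ell-1$ applications of the Cauchy--Schwarz inequality, the average is bounded by the $U^{\ell-1}$ norm of $f_{j}$ on $(\Z/\tilde N\Z)^{D}$. This is at most its $U^{\ell}$ norm there, which is at most $\|f_{j}\|_{U}$.
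\end{proof}

All nilmanifolds below are quotients of connected, simply connected nilpotent Lie groups.

\begin{thm}[Inverse theorem, Theorem 1.3 in \cite{GTZ}]\label{GTZ}
For every $\delta>0$ there are $C,\kappa>0$ and a finite list of $s$-step nilmanifolds, with fixed metrics, such that the following holds. If $f\colon[M]\to[-1,1]$ and $\|f\|_{U^{s+1}[M]}\geq\delta$, then
$$|\E_{n\in[M]}f(n)\Phi(g^{n}x)|\geq\kappa$$
for some $H/\Gamma$ in the list, some $g\in H$ and $x\in H/\Gamma$, and some $C$-Lipschitz function $\Phi$ with $|\Phi|\leq1$.
\end{thm}

\begin{lem}[Factorization]\label{fact}
Let $H/\Gamma$ be an $s$-step nilmanifold, and let $\h$ be the rational Lie algebra spanned by $\log\Gamma$. Let $\Phi$ be continuous on $H/\Gamma$ with $|\Phi|\leq1$, and let $p$ be a linear form on $\Z^{D}$ with coefficients in $\h\otimes{}^{*}\R$. Then there is a model function $\Psi$ with $|\Psi|\leq1$ and
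$$\lim_{N}\max_{n\in B_{N}}\bigl|\Phi(\exp(p(n))\Gamma)-\Psi^{\flat}(n)\bigr|=0.$$
\end{lem}

\begin{proof}
Let $\h^{(i)}$ be the lower central series. Consider polynomials without constant term whose part of degree $i$ has coefficients in $\h^{(i)}\otimes{}^{*}\R$ for every $i$. They have degree at most $s$, they include $p$, and by the Baker--Campbell--Hausdorff formula their exponentials form a group.

Starting from $p$, perform the following operation for $i=1,\dots,s$ in turn. Split the part of degree $i$ of the current polynomial $\tilde p$ as $e_{i}+p'_{i}+r_{i}$ according to (\ref{split}), and replace $\exp\tilde p$ by $\exp(-e_{i})\exp(\tilde p)\exp(-r_{i})$. All the brackets which arise have degree greater than $i$. So the parts of lower degree are unchanged, and the part of degree $i$ becomes $p'_{i}$. In the end,
$$\exp p=\varepsilon\cdot\exp p'\cdot\gamma,\qquad\varepsilon=\exp e_{1}\cdots\exp e_{s},\quad\gamma=\exp r_{s}\cdots\exp r_{1},\quad p'=\sum_{i}p'_{i}.$$
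We examine the three factors.

The coefficients of $e_{i}$ are $O(N^{-i})$. So there is a continuous map $\varepsilon_{0}\colon\R^{D}\to H$ such that the distance between $\varepsilon(n)$ and $\varepsilon_{0}(n/N)$ tends to $0$ along the ultrafilter, uniformly on $B_{N}$.

The polynomial $\log(\gamma(n)^{-1}\gamma(n+h))$ in $(n,h)$ vanishes at $h=0$ and has rational coefficients with bounded denominators. Hence there is $q$, independent of $N$, such that $\gamma(n)\Gamma$ depends only on $n$ modulo $q$. Rational points of bounded denominator lie in finitely many cosets of $\Gamma$. So there are fixed elements $\gamma_{b}\in\exp\h$, $b\in(\Z/q\Z)^{D}$, with $\gamma(n)\Gamma=\gamma_{n\bmod q}\Gamma$ for all $N$ in a member of the ultrafilter.

Expanding the coefficients of $p'_{i}$ in the basis of $\mathcal I_{i}$, we get $p'=\sum_{\theta\in\Theta}\theta\,p_{\theta}$. Here $\Theta$ is a finite label set, and $p_{\theta}\colon\Q^{D}\to\h$ is a homogeneous polynomial of degree $\deg\theta$. Since $\g_{\Theta}$ is free, there is a homomorphism $\varphi\colon\g_{\Theta}\to\h$ with $\varphi(x^{\theta})=p_{\theta}(x)$. Then $p'=\varphi\circ P_{\Theta}$.

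For $(u,\zeta)\in L$ and $g\in G_{\Theta}(\R)$, define
$$\Psi(u,\zeta,g)=\Phi\bigl(\varepsilon_{0}(u)\,\varphi(g)\,\gamma_{\zeta\bmod q}\Gamma\bigr).$$
Some lattice $\Gamma'\subset G_{\Theta}(\Q)$ is mapped by $\varphi$ into $\bigcap_{b}\gamma_{b}\Gamma\gamma_{b}^{-1}$. Thus $\Psi$ is a continuous function on $L\times G_{\Theta}(\R)/\Gamma'$, and so on $L\times Y_{\Theta}$. It has the required property.
\end{proof}

\begin{cor}[Modified inverse theorem]\label{inv}
For every $\delta>0$ there is $\kappa(\delta)>0$ such that the following holds. If $f_{N}\colon\Z^{D}\to[-1,1]$ is supported in $B_{N}$ and $\lim_{N}\|f_{N}\|_{U}\geq\delta$, then there is a model function $\Psi$ with $|\Psi|\leq1$ and
$$\Bigl|\lim_{N}N^{-D}\sum_{n}f_{N}(n)\Psi^{\flat}(n)\Bigr|\geq\kappa(\delta).$$
\end{cor}

\begin{proof}
Let $M=(10N)^{D}$. The map $\iota(n)=M/2+\sum_{i}n_{i}(10N)^{i-1}$ is a Freiman isomorphism from $B_{N}$ onto a subset of $[M]$, so it preserves parallelepipeds in both directions. The function obtained by transporting $f_{N}$ therefore has $U^{s+1}[M]$ norm bounded below in terms of $\delta$. By Theorem \ref{GTZ}, $f_{N}$ correlates with $\Phi(g^{\iota(n)}x)$, with a lower bound depending only on $\delta$, $D$ and $\ell$.

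Along the ultrafilter the nilmanifold $H/\Gamma$ is constant. Write $g^{M/2}x=g_{0}\Gamma$ with $g_{0}$ in a fixed compact set. Then $g^{\iota(n)}x=g_{0}\exp(p(n))\Gamma$, where $p(n)=(\iota(n)-M/2)\log(g_{0}^{-1}gg_{0})$ is linear in $n$. The functions $\Phi(g_{0}\,\cdot)$ are equicontinuous, so they converge uniformly along the ultrafilter. Apply Lemma \ref{fact} to their limit.
\end{proof}

\section{Equidistribution along linear systems}

We use Theorem 8.6 of \cite{GT} for boxes with equal sides (see also the erratum \cite{GTe}). A polynomial $p$ of degree at most $s$ in the Lie algebra gives a polynomial sequence $\exp p$ for the filtration whose $i$-th term is the $\lceil i/s\rceil$-th term of the lower central series. Multiplying the horizontal character by $s!$ lets us pass from binomial to monomial coefficients. The theorem then takes the following form.

\begin{thm}[Quantitative Leibman theorem]\label{Lei}
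Let $H/\Gamma$ be a nilmanifold with rational Lie algebra $\h$, let $\Phi$ be continuous on $H/\Gamma$, and let $\delta>0$ and $t\in\N$. There exist $C>0$ and a finite set $\mathcal X$ of nonzero linear maps $\h\to\Q$ vanishing on $[\h,\h]$ such that the following holds. If $p\colon\Z^{t}\to\h\otimes\R$ is a polynomial of degree at most $s$ and
$$\Bigl|\E_{n\in[M]^{t}}\Phi(\exp(p(n))\Gamma)-\int_{H/\Gamma}\Phi\Bigr|>\delta,$$
then for some $\eta\in\mathcal X$, every coefficient of $\eta\circ p$ of degree $i\geq1$ is within $CM^{-i}$ of an integer.
\end{thm}

In the next statement the number of coordinates may be $1$ as well as $\ell$, and $\nu_{V}$ is defined using the single label set $\Theta$.

\begin{prop}[Equidistribution]\label{equi}
Let $\Theta$ be a finite label set and let $V\neq0$ be a system. For every compactly supported continuous function $\Psi$ on $(L\times Y_{\Theta})^{\ell}$,
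$$\lim_{N}N^{-\dim V}\sum_{x\in V_{\Z}}\Psi(z_{N}(x_{1}),\dots,z_{N}(x_{\ell}))=\int\Psi\,d\nu_{V}.$$
\end{prop}

\begin{proof}
Let $\h\subset\g_{\Theta}^{\ell}$ be generated by the $x^{\theta}$ with $x\in V$ and $\theta\in\Theta$, and let $b_{1},\dots,b_{t}$ be a basis of $V_{\Z}$. Fix $q\in\N$ and $\rho>0$, and split $V_{\Z}$ into progressions
$$x(n)=x_{0}+q(n_{1}b_{1}+\dots+n_{t}b_{t}),\qquad n\in[M]^{t},\quad M=\lfloor\rho N\rfloor,$$
where $x_{0}$ may depend on $N$. Boundedly many of them contribute to the sum. On each of them the coordinates in $L^{\ell}$ are nearly constant, if $q$ is highly divisible and $q\rho$ is small. It therefore suffices to prove that for every lattice $\Gamma\subset H(\Q)$ the sequence $\exp(p(n))\Gamma$, where
$$p(n)=\sum_{\theta\in\Theta}\theta_{N}\,x(n)^{\theta}\in\h\otimes\R,$$
becomes equidistributed in $H(\R)/\Gamma$ along the ultrafilter.

Suppose not. By Theorem \ref{Lei}, there is a fixed nonzero $\eta\colon\h\to\Q$, vanishing on $[\h,\h]$, such that the coefficients of $\eta\circ p$ of degree $i$ lie in $\mathcal E_{i}\oplus\mathcal R$ for all $1\leq i\leq s$. As $\eta$ cannot vanish on all generators of $\h$, the polynomial $x\mapsto\eta(x^{\theta})$ is nonzero on $V$ for some $\theta$. Let $i$ be the largest degree of such a $\theta$. The part of degree $i$ of $\eta\circ p$ is
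$$q^{i}\sum_{\deg\theta=i}\theta\cdot\eta\bigl((n_{1}b_{1}+\dots+n_{t}b_{t})^{\theta}\bigr).$$
One of its coefficients is a nontrivial rational combination of basis elements of $\mathcal I_{i}$. This contradicts (\ref{split}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{lim}]
By a diagonal argument it suffices to treat one value of $k$. Pass to a subsequence for which the algebra $\h$ generated by all the $\h_{k}(V_{n})$ has the least possible dimension. Then every proper subalgebra of $\h$ contains $\h_{k}(V_{n})$ for only finitely many $n$.

Fix a lattice $\Gamma\subset H(\Q)$, a continuous function $\Phi$ on $H(\R)/\Gamma$, and $\delta>0$. Let $\mathcal X$ be given by Theorem \ref{Lei} with $t=1$. Suppose that a subalgebra $\h'\subset\h$ satisfies
\begin{equation}\label{far}
\Bigl|\int\Phi\,d\mu_{\h'}-\int\Phi\,d\mu_{\h}\Bigr|>\delta.
\end{equation}
Choose $X\in\h'\otimes\R$ whose coordinates in a rational basis are, together with $1$, linearly independent over $\Q$. By Theorem \ref{Lei} for $\h'$, the averages of $\Phi(\exp(nX)\Gamma)$ over $[M]$ tend to $\int\Phi\,d\mu_{\h'}$. Applying Theorem \ref{Lei} for $\h$ and letting $M\to\infty$, we get $\eta(X)\in\Z$ for some $\eta\in\mathcal X$. By the choice of $X$, $\h'\subset\ker\eta$.

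Each $\ker\eta$ is a proper subalgebra, so (\ref{far}) holds with $\h'=\h_{k}(V_{n})$ for only finitely many $n$. As $\Gamma$ varies, such functions $\Phi$ are dense among the continuous functions on $H(\A)/H(\Q)$. Therefore $\mu_{\h_{k}(V_{n})}\to\mu_{\h}$.
\end{proof}

\section{Proof of the structure theorem}

\subsection{Set up}
Let $f$ be one of $f_{1},\dots,f_{r}$, and let $\Theta$ be a finite label set. By Proposition \ref{equi} with one coordinate,
\begin{equation}\label{one}
\lim_{N}N^{-D}\sum_{n}\Psi^{\flat}(n)=\int_{L_{1}\times Y_{\Theta}}\Psi
\end{equation}
for every continuous $\Psi$ on $L\times Y_{\Theta}$; the cutoff is harmless because the boundary of $L_{1}$ is null. The positive functional $\Psi\mapsto\lim_{N}N^{-D}\sum_{n}f(n)\Psi^{\flat}(n)$ is dominated by (\ref{one}). It is thus given by integration against a function $F_{\Theta}\colon L_{1}\times Y_{\Theta}\to[0,1]$. If $\Theta\subset\Theta'$, then $F_{\Theta}$ is the conditional expectation of $F_{\Theta'}$.

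Choose $\Theta_{1}\subset\Theta_{2}\subset\cdots$ such that $\|F_{\Theta_{k}}\|_{2}\to\sup_{\Theta}\|F_{\Theta}\|_{2}$ for each of the $r$ functions. This defines the model space $\Omega$ and the maps $z_{N}\colon\Z^{D}\to\Omega$. Let $F$ be the limit of the martingale $(F_{\Theta_{k}})$, extended by zero. Property (i) of Theorem \ref{str} holds along the ultrafilter by construction. By orthogonality, for every finite $\Theta$,
\begin{equation}\label{sat}
\|F_{\Theta\cup\Theta_{k}}-F_{\Theta_{k}}\|_{2}^{2}=\|F_{\Theta\cup\Theta_{k}}\|_{2}^{2}-\|F_{\Theta_{k}}\|_{2}^{2}\to0\qquad(k\to\infty).
\end{equation}

\subsection{Counting}
Let $\delta>0$. Choose $k_{0}$ and a continuous $\Phi\colon L\times Y_{k_{0}}\to[0,1]$ with
$$\|F-\Phi\|_{L^{1}(L_{1}\times Y)}<\min\{\delta,\kappa(\delta)\}.$$
Let $\Psi$ be a model function on any $L\times Y_{\Theta}$, with $|\Psi|\leq1$. For every $k\geq k_{0}$,
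$$\lim_{N}N^{-D}\sum_{n\in B_{N}}(f-\Phi^{\flat})(n)\,\Psi^{\flat}(n)=\int_{L_{1}\times Y_{\Theta\cup\Theta_{k}}}(F_{\Theta\cup\Theta_{k}}-\Phi)\Psi.$$
Letting $k\to\infty$ and using (\ref{sat}), we see that the left side has absolute value less than $\kappa(\delta)$. By Corollary \ref{inv},
$$\lim_{N}\|f\mathbf 1_{B_{N}}-\Phi^{\flat}\|_{U}<\delta.$$

Let $V$ be nondegenerate. We replace $f$ by $\Phi^{\flat}$ in one coordinate at a time using Lemma \ref{vN}, and then apply Proposition \ref{equi}. Since the boundary of $L_{1}^{\ell}$ is $\lambda_{V}$-null, this gives
$$\lim_{N}N^{-\dim V}\sum_{x\in V\cap B_{N}^{\ell}}f(x_{1})\cdots f(x_{\ell})=\int_{(L_{1}\times Y)^{\ell}}\Phi^{\otimes\ell}\,d\nu_{V}+O_{V}(\delta).$$
The restriction of $\nu_{V}$ to $(L_{1}\times Y)^{\ell}$ has marginals with densities $O_{V}(1)$. So the right side equals $\int F^{\otimes\ell}\,d\nu_{V}+O_{V}(\delta)$. As $\delta$ is arbitrary, property (ii) holds along the ultrafilter.

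Finally, there are only countably many systems, and the continuous functions on $L_{1}\times Y$ form a separable space. Hence all the limits in (i) and (ii) are attained along a single subsequence of $\mathcal N$. This proves Theorem \ref{str}.

\end{document}
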